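\documentclass[twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ov}{\overline}
\newcommand{\vep}{\varepsilon}
\newcommand{\mob}{\boldsymbol{\mu}}

\title[Finite rank and M\"obius orthogonality]{On repeated words, systems of finite rank and M\"obius orthogonality}
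\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Sarnak's conjecture, with ordinary averages, for every rank-one subshift, every interval exchange transformation and every subshift of linear complexity. We also prove it for every topological system with countably many ergodic measures, all of finite rank or locally of rank one.

These results come from one statement: disjoint copies of a single long word, placed at arbitrary positions, cannot correlate with a bounded multiplicative function whose two-point correlations vanish. The M\"obius function has this property by the recent two-point theorem of OpenAI.

\medskip\noindent\textsc{R\'esum\'e.}
En utilisant l'annulation des corr\'elations d'ordre deux de la fonction de M\"obius, nous \'etablissons la conjecture de Sarnak pour tous les sous-shifts de rang un ou de complexit\'e lin\'eaire, tous les \'echanges d'intervalles et tous les mod\`eles uniquement ergodiques des syst\`emes de rang fini.
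\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rank one and finite rank}
An ergodic automorphism has \emph{rank at most $r$} if every finite partition can be approximated by unions of levels of $r$ disjoint Rokhlin towers. It is \emph{locally of rank one} if, for some $\beta>0$, the approximation can be achieved inside a single tower of measure at least $\beta$ and of arbitrarily large height. Aperiodic automorphisms of finite rank are locally of rank one. We refer to~\cite{Fe2} for these notions.

Integers $p_n\ge2$ and $s_{n,i}\ge0$ define words
\begin{equation}\label{eq:blocks}
W_1=0,\qquad W_{n+1}=W_n1^{s_{n,0}}W_n1^{s_{n,1}}\cdots W_n1^{s_{n,p_n-1}}.
\end{equation}
The associated \emph{rank-one subshift} consists of the sequences in $\{0,1\}^\Z$ each of whose finite subwords occurs in some $W_n$. Examples of higher rank come from interval exchanges and primitive substitutions. Their codings have \emph{linear complexity}: the number of subwords of length $n$ is $O(n)$.

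\subsection{Sarnak's conjecture and two-point correlations}
Let $\mob$ be the M\"obius function. Sarnak~\cite{Sa} conjectured that
\[
\frac1N\sum_{n\le N}\mob(n)f(T^nx)\longrightarrow0
\]
whenever $(X,T)$ is a topological system of zero entropy, $f\in C(X)$ and $x\in X$.

Bourgain~\cite{Bo} treated rank-one subshifts with bounded parameters and no spacer on the last column. El Abdalaoui, Lema\'nczyk and de la Rue~\cite{ALR} covered all bounded constructions other than odometers, and some unbounded ones, by proving spectral disjointness of powers (see also Ryzhikov~\cite{Ry}). Etedadialiabadi and Gao~\cite{EG} added two further unbounded families. For interval exchanges, the results of \cite{Bo,FM,CE} were followed by the theorem of Kanigowski, Lema\'nczyk and Radziwi\l\l~\cite{KLR}, which applies to almost every interval exchange. M\"ullner~\cite{Mu} settled the case of automatic sequences. With \emph{logarithmic} averages much more is known: Frantzikinakis and Host~\cite{FH} handle all zero entropy systems with countably many ergodic measures, and McNamara~\cite{Mc} all sequences of subquadratic complexity.

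Write $\D$ for the closed unit disc. Throughout the paper, $u:\N\to\D$ is a multiplicative function, extended by $0$ to the integers $n\le0$, such that
\begin{equation}\label{eq:C2}
\frac1N\sum_{n\le N}u(an+b)\,\ov{u(a'n+b')}\longrightarrow0
\qquad(a,a'\in\N,\ b,b'\in\Z,\ ab'\ne a'b).
\end{equation}
By a recent theorem of OpenAI \cite[Section~1, corollary on affine correlations]{OA}, a multiplicative $u:\N\to\D$ satisfies~\eqref{eq:C2} as soon as, for every Dirichlet character $\chi$,
\[
\inf_{|t|\le N}\ \sum_{p\le N}\frac{1-\operatorname{Re}\bigl(u(p)\ov{\chi(p)}p^{-it}\bigr)}{p}\longrightarrow\infty .
\]
(The theorem is stated for $b,b'\ge0$; a shift of $n$ gives the general case.) In particular, \emph{everything below applies to the M\"obius and Liouville functions}. This is our only use of~\cite{OA}.

Two consequences of~\eqref{eq:C2} were already understood. It gives orthogonality to systems all of whose invariant measures have singular spectrum (see~\cite{KL}), and to systems of \emph{sublinear} measure complexity (Huang, Wang and Ye~\cite{HWY}). Neither covers finite rank: the Rudin--Shapiro system has linear complexity and a Lebesgue component~\cite{Qu}. To our knowledge, singularity of the spectrum is still open for general rank-one automorphisms and for general interval exchanges.\footnote{The preprint~\cite{Vo}, which we know only from its citation in~\cite{Ti}, concerns ordinary Chowla correlations of all orders. The full Chowla conjecture would imply Sarnak's conjecture, and hence our applications in the case $u=\mob$. We have not examined that preprint and make no use of it.}

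The difficulty is visible in the quantity
\begin{equation}\label{eq:eta}
\eta(h):=\limsup_{N\to\infty}\ \sup_{W,\cT}\ \frac1N\sum_{t\in\cT}\Bigl|\sum_{0\le j<h}u(t+j)W(j)\Bigr|,
\end{equation}
where $W$ ranges over $\D^h$ and $\cT$ over the \emph{$h$-separated} subsets of $\{1,\dots,N\}$, those whose elements differ by at least $h$. By~\eqref{eq:C2} and Chebyshev's inequality, the positions $t$ at which $u$ correlates with a given word have density $O(1/h)$. This just fails to be useful, because that many copies of the word can cover all the integers.

\subsection{Outline of the paper}
Our main result, Theorem~\ref{thm:main}, is that
\[
\eta(h)\longrightarrow0\qquad(h\to\infty).
\]
In Section~\ref{sec:sarnak} we deduce that $u$ is orthogonal to all rank-one subshifts, with no condition on the parameters (Theorem~\ref{thm:rankone}), to all sequences of linear complexity (Theorem~\ref{thm:linear}), and to all interval exchanges (Corollary~\ref{cor:iet}). The same holds for every system with countably many ergodic measures, all of finite rank or locally of rank one (Theorem~\ref{thm:models}).

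The proof of Theorem~\ref{thm:main} is by contradiction. In Section~\ref{sec:flat} we replace $W$ by a word whose Fourier transform is $O(\sqrt h)$. Multiplicativity forces the copies of this word near $px$ and near $qx$, for many primes $p,q$ of size $P$, to be in one of $O(P^2)$ relative positions, which we call offsets (Section~\ref{sec:offsets}). In Section~\ref{sec:additive} we use much smaller primes to confine many offsets to a set with slowly growing sumsets. A matrix concentration inequality then shows that, with positive probability, the position of one copy determines that of the other (Section~\ref{sec:matrices}). In Section~\ref{sec:main} this is shown to contradict~\eqref{eq:C2}.

Several ideas are borrowed. The use of the Tur\'an--Kubilius inequality is that of K\'atai~\cite{Ka}; compare~\cite{BSZ}. Relating local obstructions at $px$ and $qx$, and following these relations along products of primes, is the strategy of Matom\"aki, Radziwi\l\l\ and Tao~\cite{MRT} and of Walsh~\cite{Wa} for Fourier uniformity. Concentration over the residues modulo many primes is used, in scalar form, by Tao~\cite{Ta}.

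\section{Reduction to a flat word}\label{sec:flat}

From here to the end of Section~\ref{sec:main}, we assume that $\eta(h)$ does not tend to $0$. The letters $c,C$ denote positive constants which may change from line to line. They never depend on the parameters $h,N,R,P$ introduced below. The symbol $\E$ denotes a uniform average.

In~\eqref{eq:eta}, discard the $t$ for which the inner sum is small, and sort the others by the argument of this sum. We obtain infinitely many even $h$ with the following property. For arbitrarily large $N$, there are $W\in\D^{h/2}$ and an $(h/2)$-separated set $\cT\subset\{1,\dots,N\}$ such that
\begin{equation}\label{eq:counter}
|\cT|\ge cN/h,\qquad \operatorname{Re}\sum_{0\le j<h/2}u(t+j)W(j)\ge ch\quad(t\in\cT).
\end{equation}
For each of these $h$, which we take large, we fix such data with $N\ge h^3$ so large that
\begin{equation}\label{eq:C2q}
\Bigl|\sum_{1\le n\le X}u(an+b)\ov{u(a'n+b')}\Bigr|\le \frac X{h^2}
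\end{equation}
whenever $X\ge N/h$, $1\le a,a'\le h$, $|b|,|b'|\le h^2$ and $ab'\ne a'b$. For $j,t\in\Z$ set
\[
B(j):=\Bigl(1-\frac{|j|}h\Bigr)_+\E_{t'\in\cT}\,u(t'+j),\qquad
Z(t):=\frac1h\sum_j u(t+j)\ov{B(j)}.
\]
Then $B$ is supported in $(-h,h)$, $|B|\le1$, $\|B\|_2^2\le h$ and $|Z|\le1$. By~\eqref{eq:counter} and the Cauchy--Schwarz inequality,
\[
\E_{t\in\cT}Z(t)=\frac1h\sum_j\Bigl(1-\frac{|j|}h\Bigr)_+\bigl|\E_{t\in\cT}u(t+j)\bigr|^2\ge c.
\]
Hence there is a constant $c_0>0$ such that the set of \emph{markers}
\[
\cM:=\{t\in\cT:\ |Z(t)|\ge2c_0\}
\]
satisfies $cN/h\le|\cM|\le CN/h$.

\begin{Lemma}\label{lem:flat}
\begin{enumerate}
\item[(i)] For every $\varphi\in\ell^2(\Z)$, $\ \sum_k\bigl|\sum_jB(j+k)\varphi(j)\bigr|^2\le Ch\|\varphi\|_2^2$.
\item[(ii)] If $X\ge N/h$, $1\le a,a'\le h$ and $|b|,|b'|\le10h$, then
\[
\Bigl|\sum_{1\le s\le X}Z(as+b)\ov{Z(a's+b')}\Bigr|\le C\,\frac Xh\,\frac{\gcd(a,a')}{a}.
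\]
\item[(iii)] For $m\le h$, each residue class modulo $m$ contains at most $CN/(mh)$ markers.
\end{enumerate}
\end{Lemma}

\begin{proof}
There are $(h-|j|)_+$ pairs $0\le k,k'<h$ with $k-k'=j$. So, for $|\zeta|=1$,
\begin{align*}
\Bigl|\sum_jB(j)\zeta^j\Bigr|^2
&\le\E_{t\in\cT}\,\E_{0\le k'<h}\Bigl|\sum_{0\le k<h}u(t-k'+k)\zeta^k\Bigr|^2\\
&\le\frac2{h|\cT|}\sum_{-h<n\le N}\Bigl|\sum_{0\le k<h}u(n+k)\zeta^k\Bigr|^2 .
\end{align*}
This is at most $Ch$ by~\eqref{eq:C2q}, and (i) follows from Plancherel's theorem.

For (ii), expand both factors. At most $3h\gcd(a,a')/a$ pairs $(j,j')\in(-h,h)^2$ satisfy $a'(b+j)=a(b'+j')$, and each contributes at most $X/h^2$. By~\eqref{eq:C2q}, the other pairs contribute at most $4X/h^2$ in total.

Finally, (iii) follows from (ii) with $a=a'=m$, $-m<b=b'\le0$ and $X=\lceil N/m\rceil$.
\end{proof}

For a prime $p$, put
\[
Z_p(t):=\frac ph\sum_n u(n)\ov{B(pn-t)},\qquad
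\Delta_p:=\frac hN\sum_{t\le3N}|Z(t)|^2\,\bigl|Z(t)-u(p)Z_p(t)\bigr|^2 .
\]
The last sum includes negative $t$; note that $Z(t)=0$ for $t\le-h$. Given $R$, let
\[
P:=R^{1500},\quad \cA:=\{\text{primes in }[R,2R)\},\quad \cP:=\{\text{primes in }[P,2P)\}.
\]

\begin{Lemma}\label{lem:TK}
There is a sequence of pairs of integers $(R,h)$, with $R\to\infty$ and $h\ge16^P$, along which $\E_{a\in\cA}\Delta_a+\E_{p\in\cP}\Delta_p\to0$.
\end{Lemma}

\begin{proof}
Fix $X$, and let $h$ be large in terms of $X$. Enlarge $(-h,h)$ to an interval whose length is at most $3h$ and is divisible by all primes $p\le X$. For any $t$, the functions $j\mapsto p^{-1/2}(p\mathbf 1_{p\mid t+j}-1)$ are orthogonal on this interval, with squared norms at most $3h$. Bessel's inequality gives
\[
\sum_{p\le X}\frac1p\,\Bigl|Z(t)-\frac ph\sum_nu(pn)\ov{B(pn-t)}\Bigr|^2\le3 .
\]
Replacing $u(pn)$ by $u(p)u(n)$ affects only the terms with $p\mid n$, and changes the expression inside the modulus by $O(1/p)$. Also $\sum_{t\le3N}|Z(t)|^2\le CN/h$ by Lemma~\ref{lem:flat}(ii). Thus $\sum_{p\le X}\Delta_p/p\le C$, with $C$ independent of $X$.

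Pass to a subsequence of the $h$ along which every $\Delta_p$ converges. Let $D_i$ be the mean of the limits over the primes in $[2^i,2^{i+1})$. By Chebyshev's estimates $\sum_iD_i/i<\infty$, hence $\sum_i(D_i+D_{1500i})/i<\infty$. So $D_i+D_{1500i}\to0$ along a subsequence. Take $R=2^i$, and then $h$ large enough.
\end{proof}

We fix this sequence. The notation $o(1)$ refers to it, and $R$ is always assumed to be large. Note that $h$ exceeds both $\prod_{p\in\cP}p$ and any fixed power of $P$.

\section{Offsets between markers}\label{sec:offsets}

For real $y$, let $\tau(y)$ be the marker $t$ such that $t\le y<t+h/2$, if there is one. We call $y$ \emph{$p$-good} if $\tau(y)$ is defined and $|Z_p(\tau(y))|\ge c_0$. By the definitions of $\cM$ and $\Delta_p$,
\begin{equation}\label{eq:good}
\operatorname{Leb}\{y:\ \tau(y)\text{ is defined and $y$ is not $p$-good}\}\le CN\Delta_p .
\end{equation}
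In probabilistic statements, $x$ is uniform in $(0,N/P]$, the primes $p,q,r$ are uniform in $\cP$, and all these variables are independent. The lower bound on $|\cM|$ and Lemma~\ref{lem:flat}(iii) give, for each fixed $p\in\cP$,
\begin{equation}\label{eq:equi}
\PP_x\bigl(\tau(px)\text{ is defined}\bigr)\ge c,\qquad
\PP_x\bigl(\tau(px)\equiv b \bmod m\bigr)\le \frac Cm\quad(m\le h,\ b\in\Z).
\end{equation}

Let $S\in\{R,P\}$, and let $p\ne q$ be primes in $[S,2S)$. With $c_1:=c_0^2/32$, define
\[
\kappa_{p,q}(\delta):=\sum_{pv'-qv=\delta}B(v)\ov{B(v')},\qquad
\cD_{p,q}:=\{\delta\in\Z:\ |\kappa_{p,q}(\delta)|\ge c_1h/S\}.
\]
Then $\cD_{q,p}=-\cD_{p,q}\subset[-4Sh,4Sh]$, and
\begin{equation}\label{eq:kappa}
\kappa_{p,q}(qt-pt')=\sum_nB(pn-t)\ov{B(qn-t')}\qquad(t,t'\in\Z).
\end{equation}
When $\tau(py)$ and $\tau(qy)$ are defined, the \emph{offset} of the triple $(y,p,q)$ is
\[
\delta(y,p,q):=q\,\tau(py)-p\,\tau(qy).
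\]
The triple is \emph{resonant} if its offset is defined and belongs to $\cD_{p,q}$. A triple with $p=q$ is never called resonant.

\begin{Lemma}\label{lem:offsets}
We have $|\cD_{p,q}|\le CS^2$. Moreover, there is a constant $C_0$ with the following property. If $p_1,\dots,p_{C_0}$ are distinct primes in $[S,2S)$ and $p_iy$ is $p_i$-good for every $i$, then some triple $(y,p_i,p_{i'})$ is resonant.
\end{Lemma}

\begin{proof}
Every integer is uniquely of the form $qt-pt'$ with $0\le t<p$. For fixed $t$, apply Lemma~\ref{lem:flat}(i) to the function supported on $q\Z$ with $\varphi(qn)=\ov{B(pn-t)}$. Summing over $t$ and using~\eqref{eq:kappa}, we get $\sum_\delta|\kappa_{p,q}(\delta)|^2\le Ch\|B\|_2^2\le Ch^2$. The first assertion follows.

For the second, let $w_i(n):=B(p_in-\tau(p_iy))$. These vectors are supported in a common set of at most $4h/S$ integers, namely $|n-y|<3h/(2S)$. They satisfy $\|w_i\|_2^2\le3h/S$ and $|\langle u,w_i\rangle|\ge c_0h/(2S)$. If no triple is resonant, then for suitable $\zeta_i$ of modulus one,
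\[
\Bigl(\frac{C_0c_0h}{2S}\Bigr)^2\le\frac{4h}S\Bigl\|\sum_i\zeta_iw_i\Bigr\|_2^2\le\frac{4h^2}{S^2}\bigl(3C_0+c_1C_0^2\bigr).
\]
This is false for $C_0>96/c_0^2$.
\end{proof}

Let $\cE$ be the union of $\{0\}$ and of all the sets $\cD_{a,a'}$ with $a\neq a'$ in $\cA$. It is symmetric, and $|\cE|\le CR^4$. For $d\ge1$, let $\cX_d$ be the set of sums of $2d$ numbers of the form $e/(a_0a_1\cdots a_d)$, with $e\in\cE$ and $a_i\in\cA$. Then
\begin{equation}\label{eq:Xd}
|\cX_d|\le(CR^{d+5})^{2d}.
\end{equation}
The next lemma moves resonant triples by ratios of products of small primes.

\begin{Lemma}\label{lem:transport}
Fix $d\ge1$ and $\alpha>0$. Let $E\subset(0,N/P]\times\cP^2$ be a set of resonant triples of probability at least $\alpha$. Choose independently and uniformly $y\in(0,N/(PR^d)]$, $p,q\in\cP$ and $\mathbf a,\mathbf a'\in\cA^d$, and put $m=a_1\cdots a_d$, $m'=a'_1\cdots a'_d$. Then, with probability at least $c(\alpha,d)>0$, both $(my,p,q)$ and $(m'y,p,q)$ belong to $E$, and the numbers
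\[
\xi:=\frac{\tau(pmy)}m-\frac{\tau(pm'y)}{m'},\qquad \xi':=\frac{\tau(qmy)}m-\frac{\tau(qm'y)}{m'}
\]
belong to $\cX_d$. The offsets $\delta,\delta'$ of these two triples then satisfy
\begin{equation}\label{eq:transport}
\delta'=\frac{m'}m\,\delta-m'(q\xi-p\xi').
\end{equation}
\end{Lemma}

\begin{proof}
Given $(y,p,q)$, let $V$ be the set of $\mathbf a\in\cA^d$ such that $(my,p,q)\in E$ and both $pmy$ and $qmy$ are $a_i$-good for every $i$. For fixed $\mathbf a$, the variable $my$ is uniform in $(0,\theta N/P]$ for some $\theta\in[1,2^d]$. So by~\eqref{eq:good} and Lemma~\ref{lem:TK}, the expected density of $V$ in $\cA^d$ is at least $2^{-d}\alpha-o(1)$.

Consider a line of $\cA^d$ on which only the $i$-th coordinate varies. The number $z=pmy/a_i$ is constant on it. Call two points of $V$ on this line \emph{adjacent} if their $i$-th coordinates $a,a''$ make $(z,a,a'')$ resonant. The values of $\tau(pmy)/m$ at two adjacent points differ by an element of $\cE$ divided by a product of $d+1$ primes of $\cA$. By Lemma~\ref{lem:offsets}, a maximal family of pairwise non-adjacent points of $V$ on the line has fewer than $C_0$ members. Number them, and label each point of $V$ on the line by the number of a member which is equal or adjacent to it.

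Do this for all lines, and again with $q$ in place of $p$. Each point of $V$ receives $2d$ labels, so all labels are constant on some $V'\subset V$ with $|V'|\ge C_0^{-2d}|V|$. Let $\gamma$ be the density of $V'$. By $d$ applications of the Cauchy--Schwarz inequality, a proportion at least $\gamma^{2^d}$ of the pairs $(\mathbf a,\mathbf a')$ satisfy $\prod_i\{a_i,a'_i\}\subset V'$. For such a pair, go from $\mathbf a$ to $\mathbf a'$ by changing one coordinate at a time. Each change is made of at most two moves between adjacent points, so $\xi,\xi'\in\cX_d$. Jensen's inequality now gives the lower bound on the probability. Formula~\eqref{eq:transport} is immediate from the definitions.
\end{proof}

\section{Additive structure of the offsets}\label{sec:additive}

Put $Y:=P/R^7=R^{1493}$ and $L:=(Y!)^R$. We use the increasing sequence of finite symmetric sets
\[
\Lambda_s:=\Bigl\{\sum_{e\in\cE}r_e\,e:\ r_e\in L^{-s}\Z,\ |r_e|\le L^s\Bigr\}\subset\Q\qquad(s\ge0).
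\]
Call a rational number \emph{admissible} if it can be written $n/n'$, where $|n|\le2^R$, $1\le n'\le2^R$ and $n'$ has no prime factor larger than $Y$. Such an $n'$ divides $L$, and $R2^R\le L$. Hence we have the following rule, which we use without further mention:
\begin{quote}
\emph{A linear combination of at most $R$ elements of $\Lambda_s$ with admissible coefficients belongs to $\Lambda_{s+1}$.}
\end{quote}
Any fixed power of $P$ is smaller than $2^R$, and $\cE\subset\Lambda_0$. So the term $m'(q\xi-p\xi')$ in~\eqref{eq:transport} belongs to $\Lambda_1$, and so does the difference of two such terms.

\subsection{Isolated offsets}
For $p\ne q$ in $\cP$, call $\delta\in\cD_{p,q}$ \emph{isolated} if $\delta+\Lambda_1$ contains at most $R^{16}$ elements of $\cD_{p,q}$.

\begin{Lemma}\label{lem:isolated}
The probability that $(x,p,q)$ is resonant and has an isolated offset is $o(1)$.
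\end{Lemma}

\begin{proof}
Suppose that this event $E$ has probability at least $\alpha>0$ along a subsequence. In this proof, constants may depend on $\alpha$. Apply Lemma~\ref{lem:transport} with $d=17$.

If the map $(\xi,\xi')\mapsto q\xi-p\xi'$ is not injective on $\cX_{17}^2$, then $p/q$ is a quotient of two nonzero differences of elements of $\cX_{17}$. By~\eqref{eq:Xd}, this happens for at most $|\cX_{17}|^4\le CR^{2992}=o(|\cP|^2)$ pairs $p\ne q$. We discard these pairs. We also discard the event $\gcd(m,m')>1$, which has probability $o(1)$.

On what remains of the event of Lemma~\ref{lem:transport}, fix $p,q,\mathbf a,\mathbf a'$ and $\delta$. By~\eqref{eq:transport}, any two possible values of $\delta'$ differ by an element of $\Lambda_1$. These values are isolated, so there are at most $R^{16}$ of them. Each determines $\xi$, by injectivity. In turn $\xi$ determines $\tau(pmy)$ modulo $m$, because $mm'\xi\equiv m'\tau(pmy)\pmod m$. Thus $\tau(pmy)$ modulo $m$ lies in a set of at most $R^{16}\le m/R$ residues which depends only on $p,q,\mathbf a,\mathbf a',\delta$. For discarded parameters we take this set to be empty.

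Given the other variables, the density of $my$ is at most $P/N$, so we may replace $my$ by $x$ without decreasing the probability. We then fix suitable $p,q,\mathbf a'$. We obtain sets $\cR(\delta,\mathbf a)\subset\Z/m\Z$, of density at most $1/R$, such that the event
\begin{equation}\label{eq:residue}
(x,p,q)\text{ is resonant}\quad\text{and}\quad \tau(px)\bmod m\in\cR\bigl(\delta(x,p,q),\mathbf a\bigr)
\end{equation}
has probability at least $c$ in $(x,\mathbf a)$.

Take $\ell=3001$ independent copies of $\mathbf a$. By Jensen's inequality, \eqref{eq:residue} holds for all of them with probability at least $c^\ell$. Their products are pairwise coprime with probability $1-o(1)$. On the other hand, fix $\ell$ tuples with pairwise coprime products, and fix $\delta\in\cD_{p,q}$. By the Chinese remainder theorem and~\eqref{eq:equi}, $\tau(px)$ satisfies the $\ell$ corresponding congruence conditions with probability at most $CR^{-\ell}$. Summing over $\delta$ gives
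\[
c^\ell-o(1)\le CP^2R^{-\ell}=C/R,
\]
which is a contradiction.
\end{proof}

\subsection{Large denominators}
We say that an integer $\delta\notin\Lambda_6$ has \emph{colour} $Q$ if $Q$ is a prime in $(Y,Y^2]$ and $Q\delta\in\Lambda_4$. In this case, for an integer $n$,
\begin{equation}\label{eq:bezout}
|n|\le2^R\ \text{ and }\ n\delta\in\Lambda_5\quad\Longrightarrow\quad Q\mid n .
\end{equation}
Indeed, otherwise B\'ezout's identity would give $\delta\in\Lambda_6$. In particular an integer has at most one colour, and $-\delta$ has the same colour as $\delta$.

\begin{Lemma}\label{lem:colours}
There are sets $\cQ_{p,q}$, each made of at most $Y$ primes from $(Y,Y^2]$, with the following property. Outside an event of probability $o(1)$, if $(x,p,q)$ is resonant, then its offset either lies in $\Lambda_6$ or has a colour in $\cQ_{p,q}$.
\end{Lemma}

\begin{proof}
For each pair $p\ne q$, choose a maximal family of non-isolated elements of $\cD_{p,q}$, no two of which differ by an element of $\Lambda_2$. Call them \emph{centres}. The sets $\pi+\Lambda_1$, for distinct centres $\pi$, are disjoint. So the number of centres is at most
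\begin{equation}\label{eq:centres}
CP^2/R^{16}=CR^{2984}.
\end{equation}
Attach to each non-isolated $\delta$ a centre $\pi(\delta)$ with $\delta-\pi(\delta)\in\Lambda_2$. If $\delta_1,\delta_2$ have the same centre and have colours $Q_1,Q_2$, then $Q_1\delta_2\in\Lambda_5$, so $Q_1=Q_2$ by~\eqref{eq:bezout}. Let $\cQ_{p,q}$ be the set of $Q$ such that at least $Y/R$ different centres are attached to elements of colour $Q$. By~\eqref{eq:centres}, $|\cQ_{p,q}|\le CR^{1492}\le Y$.

Among the resonant triples whose offset is neither isolated nor in $\Lambda_6$, let $E_1$ consist of those whose offset has no colour, and $E_2$ of those whose offset has a colour outside $\cQ_{p,q}$. By Lemma~\ref{lem:isolated}, it is enough to show that both have probability $o(1)$.

Suppose that one of them, $E$, has probability at least $\alpha>0$ along a subsequence. Apply Lemma~\ref{lem:transport} with $d=2985$. An integer $m'$ comes from at most $d!$ tuples $\mathbf a'$. So we can fix $y,p,q,\mathbf a$ such that the event of that lemma occurs for at least $c(\alpha)(R/\log R)^{d}$ different values $m'\le(2R)^d$. Let $\delta=\delta(my,p,q)$. If two of these values $m'_1,m'_2$ lead to offsets with the same centre, then~\eqref{eq:transport} gives
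\begin{equation}\label{eq:torsion}
(m'_1-m'_2)\,\delta\in\Lambda_3 .
\end{equation}

Assume that $E=E_1$. By~\eqref{eq:centres} there are more values of $m'$ than centres. So $n\delta\in\Lambda_3$ for some $1\le n\le(2R)^{2985}<Y^2$. Write $n=n_0Q$, where $n_0$ has no prime factor larger than $Y$, and $Q$ is either $1$ or a prime in $(Y,Y^2]$. Then $Q\delta\in\Lambda_4$. So $\delta$ lies in $\Lambda_6$ or has a colour, contrary to the definition of $E_1$.

Assume that $E=E_2$, and let $Q$ be the colour of $\delta$. Each of the offsets $\delta'$ has a colour, and $Q\delta'\in\Lambda_5$ by~\eqref{eq:transport}. So they all have colour $Q$. By~\eqref{eq:torsion} and~\eqref{eq:bezout}, the values of $m'$ leading to a given centre are congruent modulo $Q$, so there are at most $2(2R)^d/Y$ of them. Hence at least $c(\alpha)Y/(\log R)^d\ge Y/R$ centres occur. This means that $Q\in\cQ_{p,q}$, contrary to the definition of $E_2$.
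\end{proof}

We write $\Gamma^{(n)}$ for the sumset of $n$ copies of a set $\Gamma$, with $\Gamma^{(0)}=\{0\}$.

\begin{Prop}\label{prop:additive}
There are a prime $q\in\cP$ and a finite symmetric set $\Gamma_0\subset\Q$ containing $0$ such that $|\Gamma_0^{(2P)}|\le e^{P/R}$ and
\[
\PP_{x,p}\bigl((x,p,q)\text{ is resonant and }\delta(x,p,q)\in\Gamma_0\bigr)\ge c .
\]
\end{Prop}

\begin{proof}
Say that $(x,p,q,r)$ is a \emph{triangle} if $(x,p,q)$, $(x,q,r)$ and $(x,p,r)$ are all resonant. By Lemma~\ref{lem:offsets} and Ramsey's theorem, there is a constant $C_1$ such that, among any $C_1$ distinct primes $p_i\in\cP$ for which $p_ix$ is $p_i$-good, three form a triangle. By \eqref{eq:good}, \eqref{eq:equi} and Lemma~\ref{lem:TK}, $px$ is $p$-good with probability at least $c$. Drawing $C_1$ independent primes and using Jensen's inequality, we see that triangles have probability at least $c$.

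Consider a triangle whose offsets $\delta(x,p,q)$, $\delta(x,q,r)$, $\delta(x,p,r)$ have colours $Q,Q',Q''$. The identity
\[
r\,\delta(x,p,q)=q\,\delta(x,p,r)-p\,\delta(x,q,r)
\]
shows that $rQ'Q''\delta(x,p,q)\in\Lambda_5$. By~\eqref{eq:bezout}, $Q\in\{r,Q',Q''\}$. The case $Q=r$ has probability at most $1/|\cP|$, because $Q$ depends only on $(x,p,q)$.

Now use Lemma~\ref{lem:colours}. Outside an event of probability $o(1)$, either one of the offsets of a triangle lies in $\Lambda_6$, or $\delta(x,p,q)$ has a colour in $\cQ_{q,r}\cup\cQ_{p,r}$. Permuting the names of the primes, we find that with probability at least $c$, the triple $(x,p,q)$ is resonant and its offset lies in $\Lambda_6$ or has a colour in $\cQ_{q,r}$. Fix $q\ne r$ for which this holds with probability at least $c$ in $(x,p)$.

Let $Q_*$ be the product of the primes in $\cQ_{q,r}$, so that $Q_*\le Y^{2Y}\le L$. The set $\Gamma_0:=Q_*^{-1}\Lambda_7$ contains all the offsets just described, and
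\[
\log|\Gamma_0^{(2P)}|\le|\cE|\log(4PL^{14}+1)\le CR^5\,Y\log Y\le P/R. \qedhere
\]
\end{proof}

\section{Periodic matrices and concentration of the offsets}\label{sec:matrices}

We use the matrix Hoeffding inequality \cite[Theorem~1.3]{Tr} in the following form. If $X_1,\dots,X_K$ are independent Hermitian $n\times n$ random matrices with mean zero and operator norm at most $C$, then
\begin{equation}\label{eq:hoeffding}
\PP\Bigl(\Bigl\|\frac1K\sum_iX_i\Bigr\|\ge\vep\Bigr)\le2n\exp\Bigl(-\frac{\vep^2K}{8C^2}\Bigr).
\end{equation}

\begin{Lemma}\label{lem:periodic}
Let $\Gamma\subset\Z$ be a symmetric set containing $0$, with $|\Gamma^{(P)}|\le e^{P/R}$. For each $p\in\cP$, let $A_p$ be a Hermitian matrix indexed by $\Z$ whose rows have $\ell^1$ norm at most $C$. Assume that $A_p(v+p,v'+p)=A_p(v,v')$, and that $A_p(v,v')=0$ unless $v'-v\in\Gamma$. Put $\alpha_p(k):=\E_{0\le v<p}A_p(v,v+k)$. Then
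\[
\E_p\langle A_pB,B\rangle=\E_p\sum_k\alpha_p(k)\sum_vB(v+k)\ov{B(v)}+o(h).
\]
\end{Lemma}

\begin{proof}
Let $M_p(v,v'):=A_p(v,v')-\alpha_p(v'-v)$ and $M:=\E_pM_p$. We must show that $\langle MB,B\rangle=o(h)$.

There is $0\le n<P$ with $|\Gamma^{(n+1)}|\le e^{1/R}|\Gamma^{(n)}|$. Set $F:=\Gamma^{(n)}$. For $k\in\Gamma$, both $F$ and $F-k$ are contained in $\Gamma^{(n+1)}$, so $|F\cap(F-k)|\ge(1-2/R)|F|$. Writing $B_w:=B\,\mathbf 1_{w+F}$, we get
\begin{align*}
\frac1{|F|}\sum_{w\in\Z}\langle MB_w,B_w\rangle
&=\sum_{v,k}M(v,v+k)B(v+k)\ov{B(v)}\,\frac{|F\cap(F-k)|}{|F|}\\
&=\langle MB,B\rangle+O(h/R).
\end{align*}
Let $g(w)$ be the operator norm of the matrix $\bigl(M(w+v,w+v')\bigr)_{v,v'\in F}$. The function $g$ has period $\prod_{p\in\cP}p\le h$. If $\bar g$ is its mean, the left-hand side above has modulus at most
\[
\frac1{|F|}\sum_{v\in F}\sum_{w\in\Z}g(w)|B(w+v)|^2\le3h\,\bar g .
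\]
Let $w$ be uniform over a period. By the Chinese remainder theorem, the matrices $\bigl(M_p(w+v,w+v')\bigr)_{v,v'\in F}$, for $p\in\cP$, are independent. They are Hermitian, have mean zero, and have bounded norm by Schur's test. Since $\log|F|\le P/R=o(|\cP|)$, inequality~\eqref{eq:hoeffding} gives $\bar g=o(1)$.
\end{proof}

From now on, $q$ is the prime given by Proposition~\ref{prop:additive}.

\begin{Prop}\label{prop:maps}
For each $p\in\cP$ there is an integer-valued map $\Phi_p$, defined on a (possibly empty) union of residue classes modulo $q$, such that:
\begin{enumerate}
\item[(i)] $\Phi_p(t+q)=\Phi_p(t)+p$ and $|\Phi_p(t)-pt/q|\le4h$;
\item[(ii)] every integer has at most $C$ preimages under $\Phi_p$;
\item[(iii)] $\E_p\,\bigl|\{t\in\cM:\ \Phi_p(t)\in\cM\}\bigr|\ge cN/h$.
\end{enumerate}
\end{Prop}

\begin{proof}
For an integer $\delta\in\Gamma_0$, let $\nu_p(\delta)$ be the probability, in $x$, that $(x,p,q)$ is resonant with offset $\delta$. Put $\nu_p(\delta)=0$ for the other integers. Then $\E_p\nu_p(\Z)\ge c$. Since $\nu_q=0$, we take all the matrices below to be zero for $p=q$. The offset modulo $p$ determines $\tau(px)$ modulo $p$, and the offset modulo $q$ determines $\tau(qx)$ modulo $q$. So by~\eqref{eq:equi},
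\begin{equation}\label{eq:marginals}
\nu_p(b+p\Z)\le C/P,\qquad\nu_p(b+q\Z)\le C/P\qquad(b\in\Z).
\end{equation}

Choose complex numbers $\sigma_p(\delta)$ of modulus $P\nu_p(\delta)$ with $\sigma_p(\delta)\kappa_{p,q}(\delta)\ge0$, and define a matrix by $V_p(v',v):=\sigma_p(pv'-qv)$. By~\eqref{eq:marginals}, its rows and columns have $\ell^1$ norm at most $C$. Moreover
\[
\langle V_pB,B\rangle=\sum_\delta\sigma_p(\delta)\kappa_{p,q}(\delta)\ge c_1h\,\nu_p(\Z).
\]
Put $A_p:=V_p^*V_p$. As $\|B\|_2^2\le h$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:lower}
\E_p\langle A_pB,B\rangle=\E_p\|V_pB\|_2^2\ge ch .
\end{equation}
The matrices $A_p$ satisfy the assumptions of Lemma~\ref{lem:periodic} with $\Gamma=\Z\cap q^{-1}\Gamma_0^{(2)}$. Since $(v,v')\mapsto pv'-qv$ is a bijection from $\{0,\dots,p-1\}\times\Z$ to $\Z$,
\[
\alpha_p(k)=\frac1p\sum_\delta\ov{\sigma_p(\delta)}\,\sigma_p(\delta-qk).
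\]
Thus $|\alpha_p(k)|\le P\sum_\delta\nu_p(\delta)^2$. We also have $\sum_k|\alpha_p(k)|\le C$, and therefore $\sum_k|\alpha_p(k)|^2\le CP\sum_\delta\nu_p(\delta)^2$. By Lemma~\ref{lem:flat}(i),
\[
\sum_k\Bigl|\sum_vB(v+k)\ov{B(v)}\Bigr|^2\le Ch^2.
\]
Combining these two bounds with~\eqref{eq:lower}, Lemma~\ref{lem:periodic} and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:collision}
\E_p\sum_\delta\nu_p(\delta)^2\ge c/P .
\end{equation}

In each residue class modulo $q$, select a point at which $\nu_p$ is largest. By~\eqref{eq:marginals} and~\eqref{eq:collision}, the total mass of the selected points is, on average over $p$, at least some constant $c_2>0$. Let $\cD^*_p\subset\cD_{p,q}$ be the set of selected points of mass at least $c_2/(4P)$. As $q<2P$, we have $\E_p\nu_p(\cD_p^*)\ge c_2/2$. The set $\cD_p^*$ has at most one point in each class modulo $q$ and, by~\eqref{eq:marginals}, at most $C$ points in each class modulo $p$.

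Define $\Phi_p(t)$ as the unique integer such that $q\Phi_p(t)-pt\in\cD_p^*$, if there is one. Then (i) and (ii) hold. If $\delta(x,p,q)\in\cD_p^*$, then $\Phi_p(\tau(qx))=\tau(px)\in\cM$. Each value of $\tau(qx)$ has probability at most $h/N$, and (iii) follows.
\end{proof}

\section{Correlation with a repeated word}\label{sec:main}

\begin{Th}\label{thm:main}
Let $u:\N\to\D$ be a multiplicative function satisfying~\eqref{eq:C2}. Then the quantity $\eta(h)$ defined in~\eqref{eq:eta} tends to $0$ as $h\to\infty$.
\end{Th}

\begin{proof}
Otherwise, we have all the objects constructed above. We estimate in two ways
\[
\Sigma:=\E_p\sum_{t\in\cM}u(p)\,Z_p(\Phi_p(t))\,\ov{Z(\Phi_p(t))}.
\]
Here and below, a term in which $\Phi_p$ is undefined is taken to be zero.

For every integer $t'$,
\[
\operatorname{Re}\bigl(u(p)Z_p(t')\ov{Z(t')}\bigr)\ge|Z(t')|^2-|Z(t')|\,\bigl|Z(t')-u(p)Z_p(t')\bigr| .
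\]
Sum this over $t'=\Phi_p(t)$, $t\in\cM$, noting that $t'\le3N$, and average over $p$. By Proposition~\ref{prop:maps}(iii), the first term contributes at least $cN/h$. By Proposition~\ref{prop:maps}(ii) and the Cauchy--Schwarz inequality, the second contributes at most $C(N/h)(\E_p\Delta_p)^{1/2}=o(N/h)$. Hence
\begin{equation}\label{eq:Sigma}
|\Sigma|\ge cN/h .
\end{equation}

On the other hand, the definition of $Z_p$ gives $\Sigma=\frac Ph\sum_{t\in\cM}\sum_nu(n)\ov{G(t,n)}$, where
\[
G(t,n):=\E_p\,\frac pP\,\ov{u(p)}\,B\bigl(pn-\Phi_p(t)\bigr)\,Z(\Phi_p(t)).
\]
By Proposition~\ref{prop:maps}(i), $G(t,n)=0$ unless $|n-t/q|\le5h/P$. So the double sum has at most $CN/P$ nonzero terms, and
\begin{equation}\label{eq:CS}
|\Sigma|^2\le\frac{CPN}{h^2}\sum_{1\le t\le N}\sum_n|G(t,n)|^2 .
\end{equation}
Write $t=qs+b$ and $n=s+n'$, where $-q<b\le0$, $1\le s\le X:=\lceil N/q\rceil$ and $|n'|\le6h/P$. There are at most $Ch$ pairs $(b,n')$. For each of them,
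\[
G(qs+b,s+n')=\E_p\,\beta_p\,Z\bigl(ps+\Phi_p(b)\bigr),\qquad
\beta_p:=\frac pP\,\ov{u(p)}\,B\bigl(pn'-\Phi_p(b)\bigr).
\]
The coefficients $\beta_p$ have modulus at most $2$ and do not depend on $s$. Also $|\Phi_p(b)|\le10h$. Expanding the square and using Lemma~\ref{lem:flat}(ii), we get
\[
\sum_{1\le s\le X}|G(qs+b,s+n')|^2\le\frac{CX}h\Bigl(\frac1{|\cP|}+\frac1P\Bigr)\le\frac{CN}{hP|\cP|}.
\]
Now~\eqref{eq:CS} gives $|\Sigma|^2\le CN^2/(h^2|\cP|)$. Since $|\cP|\to\infty$, this contradicts~\eqref{eq:Sigma}.
\end{proof}

\section{Sarnak's conjecture for systems of finite rank}\label{sec:sarnak}

In this section we use only Theorem~\ref{thm:main}, and the notation of its proof is released. As before, $u$ is any multiplicative function with values in $\D$ satisfying~\eqref{eq:C2}; the choice $u=\mob$ gives Sarnak's conjecture in each case. Taking a constant word in Theorem~\ref{thm:main} shows that $\sum_{n\le N}u(n)=o(N)$.

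\subsection{Rank-one subshifts}

\begin{Th}\label{thm:rankone}
Let $(\Omega,T)$ be the rank-one subshift given by arbitrary parameters $p_n\ge2$ and $s_{n,i}\ge0$. For every $f\in C(\Omega)$,
\[
\sup_{\omega\in\Omega}\Bigl|\frac1N\sum_{i\le N}u(i)f(T^i\omega)\Bigr|\longrightarrow0 .
\]
\end{Th}

\begin{proof}
By uniform approximation, we may assume that $f$ is a function on $\{0,1\}^\Z$ depending only on the coordinates in $[-k,k]$. After subtracting a constant and rescaling, we may also assume that $|f|\le1$ and that $f$ vanishes at the constant sequence $1$.

Fix $n$ such that the length $h_n$ of $W_n$ exceeds $2k$. By~\eqref{eq:blocks}, the word $\omega_{1-k}\cdots\omega_{N+k}$ occurs in a concatenation of copies of $W_n$ and symbols $1$. On each copy, with $k$ positions removed at both ends, the sequence $f(T^i\omega)$ reads the same word of length $h_n-2k$. At distance more than $k$ from all the copies, it vanishes. The remaining positions, together with those in the incomplete copies at the two ends, number at most $4kN/h_n+O(h_n)$. So the upper limit of the supremum in the statement is at most $\eta(h_n-2k)+4k/h_n$. Let $n\to\infty$.
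\end{proof}

\subsection{Linear complexity and interval exchanges}
For a finite-valued sequence $z=(z_n)_{n\ge1}$, let $p_z(h)$ be the number of its distinct subwords of length $h$. The next lemma is a form of the Rauzy graph argument by which Ferenczi~\cite{Fe1} bounds rank in terms of complexity.

\begin{Lemma}\label{lem:cover}
If $\liminf p_z(h)/h<\infty$, there is a constant $K$ such that, for infinitely many $h$, the integers $n\ge h$ are covered by the occurrences in $z$ of at most $K$ words of length $h$.
\end{Lemma}

\begin{proof}
If $z$ is eventually periodic, then $p_z$ is bounded and there is nothing to prove. Assume that it is not. Looking at the increments of $p_z$ on $[m/2,m]$, for those $m$ with $p_z(m)=O(m)$, we find a constant $C$ and infinitely many $h$ such that
\[
p_z(h)\le Ch,\qquad p_z(h+1)-p_z(h)\le C .
\]
Let $w_t:=z_t\cdots z_{t+h-1}$. Call such a word \emph{special} if it has at least two right extensions in $z$. There are at most $C$ special words, and if $w_t$ is not special, it determines $w_{t+1}$. In a run of consecutive non-special words no word is repeated, since $z$ is not eventually periodic.

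Let $\ell=\lfloor h/2\rfloor$. Choose a maximal family of pairwise disjoint sets of the form $\{w_t,\dots,w_{t+\ell-1}\}$ containing no special word. It has at most $p_z(h)/\ell\le3C$ members. Let $\cW$ consist of the special words and of the last word of each member. Consider $h$ consecutive words $w_t$, none of them special. By maximality, one of the first $\ell$ belongs to a member of the family, and the last word of that member is reached at most $\ell-1$ steps later. So any $h$ consecutive words $w_t$ include an element of $\cW$, and we can take $K=4C$.
\end{proof}

\begin{Th}\label{thm:linear}
If $z$ is a finite-valued complex sequence with $\liminf p_z(h)/h<\infty$, then $\frac1N\sum_{n\le N}u(n)z_n\to0$.
\end{Th}

\begin{proof}
We may assume that $|z_n|\le1$. Fix $0<\vep<1$, take a large $h$ given by Lemma~\ref{lem:cover}, and put $\ell=\lfloor\vep h\rfloor$. Cut each of the $K$ words, from the left, into at most $2/\vep$ \emph{pieces} of length $\ell$ and a shorter remainder.

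Choose a minimal family of occurrences covering $[h,N]$. No integer lies in three of them, so there are at most $2(N+h)/h$ of them. Shrink them to obtain a partition of $[h,N]$ into intervals. Apart from at most $2\ell$ positions, each interval is a disjoint union of occurrences of pieces. Therefore
\[
\limsup_{N\to\infty}\Bigl|\frac1N\sum_{n\le N}u(n)z_n\Bigr|\le4\vep+\frac{2K}\vep\,\eta(\ell).
\]
Let $h\to\infty$ and then $\vep\to0$.
\end{proof}

\begin{Cor}\label{cor:iet}
We have $\frac1N\sum_{n\le N}u(n)f(T^nx)\to0$ for every point $x$ in each of the following cases:
\begin{enumerate}
\item[(i)] $T$ is any interval exchange transformation of $[0,1)$, and $f\in C([0,1])$;
\item[(ii)] $(X,T)$ is a subshift whose complexity satisfies $\liminf p_X(h)/h<\infty$, for instance the subshift of a primitive substitution, and $f\in C(X)$.
\end{enumerate}
\end{Cor}

\begin{proof}
In case (i) we may assume that $f$ is a step function. Let $D$ be the finite set of endpoints of the intervals defining $T$ and $f$. The word $(f(T^jy))_{0\le j<h}$ is constant on each component of the complement of $\bigcup_{0\le j<h}T^{-j}D$. So $z_n=f(T^nx)$ satisfies $p_z(h)\le2|D|h+1$. In case (ii) we may assume that $f$ depends on $k$ consecutive coordinates, and then $p_z(h)\le p_X(h+k)$. In both cases Theorem~\ref{thm:linear} applies. For the linear complexity of primitive substitutions, see~\cite{Qu}.
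\end{proof}

\subsection{Arbitrary topological models}

\begin{Def}
An ergodic system $(X,\nu,T)$ is \emph{weakly locally of rank one} if, for every measurable $f:X\to\D$ and every $\vep>0$, there is $\beta>0$ with the following property. For infinitely many $h$, there are a measurable set $F$ and a word $W\in\D^h$ such that
\[
\nu\Bigl(\bigcup_{0\le j<h}T^jF\Bigr)\ge\beta,\qquad\sum_{0\le j<h}|f(T^jx)-W(j)|\le\vep h\quad(x\in F).
\]
\end{Def}

A periodic orbit has this property: take for $F$ a single point. So does a system which is locally of rank one. Indeed, approximate $f$ in $L^1$, on a tower, by a function which is constant on the levels. By Markov's inequality we can take for $F$ at least half of the base. In particular, all ergodic systems of finite rank have the property.

\begin{Th}\label{thm:models}
Let $T$ be a homeomorphism of a compact metric space $X$. Assume that it has at most countably many ergodic invariant measures, and that each of them is weakly locally of rank one. Then, for every $f\in C(X)$,
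\[
\sup_{x\in X}\Bigl|\frac1N\sum_{n\le N}u(n)f(T^nx)\Bigr|\longrightarrow0 .
\]
Moreover, if $1=b_0<b_1<\cdots$ are integers with $b_{k+1}-b_k\to\infty$, and $(x_k)$ is any sequence in $X$, then
\begin{equation}\label{eq:momo}
\frac1{b_K}\sum_{k<K}\Bigl|\sum_{b_k\le n<b_{k+1}}u(n)f(T^nx_k)\Bigr|\longrightarrow0 .
\end{equation}
\end{Th}

For $u=\mob$, \eqref{eq:momo} is the strong MOMO property of~\cite{AKLR}.

\begin{proof}
Assume that $|f|\le1$. Let $S$ be the shift on $\D^\Z$, and let $\kappa$ be the limit of $\frac1N\sum_{n\le N}\delta_{S^nu}$ along some subsequence. Let $\rho$ be a $T\times S$-invariant probability measure on $X\times\D^\Z$ with second marginal $\kappa$. We claim that
\begin{equation}\label{eq:claim}
\psi(x,\omega):=\lim_{H\to\infty}\frac1H\sum_{0\le j<H}f(T^jx)\,\omega_j=0\qquad\rho\text{-a.e.}
\end{equation}

Suppose not. The first marginal of $\rho$ is a countable convex combination of ergodic measures, which are carried by disjoint invariant sets. Conditioning $\rho$ on a suitable invariant set of positive measure, we obtain $\vep>0$ and an invariant probability $\rho'$ with the following properties. Its first marginal is an ergodic measure $\nu$, its second marginal is at most $C\kappa$, and $|\psi|>3\vep$ almost everywhere. Take $\beta$, and then $h,F,W$, as in the definition, for this $\nu$, $f$ and $\vep$.

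By the ergodic theorem for $T\times S$ and for its inverse, we have almost everywhere
\[
\max_{0\le i<h}\Bigl|\frac1h\sum_{0\le j<h}f(T^{j-i}x)\,\omega_{j-i}-\psi(x,\omega)\Bigr|\longrightarrow0\qquad(h\to\infty).
\]
So, for large $h$, there is a set of $\rho'$-measure at least $\beta/2$ on which this maximum is less than $\vep$ and $T^{-i}x\in F$ for some $0\le i<h$. On this set, $\omega$ belongs to the open set
\[
U:=\Bigl\{\omega:\ \Bigl|\sum_{0\le j<h}W(j)\,\omega_{j-i}\Bigr|>\vep h\ \text{ for some }0\le i<h\Bigr\}.
\]
Hence $\kappa(U)\ge\beta/(2C)$. Let $\cT$ be a maximal $h$-separated set of integers $1\le t\le N$ with $|\sum_jW(j)u(t+j)|>\vep h$. Every $n\in[h,N]$ with $S^nu\in U$ lies in $(t-h,t+2h)$ for some $t\in\cT$. Along the subsequence defining $\kappa$, we therefore have $|\cT|\ge(\kappa(U)-o(1))N/(3h)$. It follows that $\eta(h)\ge\vep\beta/(6C)$ for infinitely many $h$. This contradicts Theorem~\ref{thm:main}, and proves~\eqref{eq:claim}.

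For the first assertion, take $N_k\to\infty$ and points $y_k\in X$. Every limit point $\rho$ of $\frac1{N_k}\sum_{n\le N_k}\delta_{(T^ny_k,S^nu)}$ is of the above type, and $\int f(x)\omega_0\,d\rho=0$ by~\eqref{eq:claim}.

For the second, put $y_n:=T^nx_k$ for $b_k\le n<b_{k+1}$. Since $K=o(b_K)$, every limit point $\rho$ of $\frac1{b_K}\sum_{n<b_K}\delta_{(y_n,S^nu)}$ is invariant. Along the corresponding subsequence, and for every $H$, the upper limit of the left-hand side of~\eqref{eq:momo} is at most
\[
\int\Bigl|\frac1H\sum_{0\le j<H}f(T^jx)\,\omega_j\Bigr|\,d\rho .
\]
By~\eqref{eq:claim}, this tends to $0$ as $H\to\infty$.
\end{proof}

\begin{Remark}
We do not obtain the ordinary-average version of the full theorem of~\cite{FH}, in which the ergodic measures are only assumed to have zero entropy. Nor can we drop countability in Theorem~\ref{thm:models}. Every ergodic measure of the map $(x,y)\mapsto(x,x+y)$ on the two-torus gives a rotation, and~\eqref{eq:momo} for this map is a form of the Fourier uniformity conjecture studied in~\cite{MRT}.
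\end{Remark}

\begin{thebibliography}{99}

\bibitem{AKLR} E.~H. El Abdalaoui, J.~Ku\l aga-Przymus, M.~Lema\'nczyk, T.~de la Rue, \emph{M\"obius disjointness for models of an ergodic system and beyond}, Israel J. Math. \textbf{228} (2018).

\bibitem{ALR} E.~H. El Abdalaoui, M.~Lema\'nczyk, T.~de la Rue, \emph{On spectral disjointness of powers for rank-one transformations and M\"obius orthogonality}, J. Funct. Anal. \textbf{266} (2014), 284--317.

\bibitem{Bo} J.~Bourgain, \emph{On the correlation of the Moebius function with rank-one systems}, J. Anal. Math. \textbf{120} (2013), 105--130.

\bibitem{BSZ} J.~Bourgain, P.~Sarnak, T.~Ziegler, \emph{Disjointness of Moebius from horocycle flows}, in: From Fourier analysis and number theory to Radon transforms and geometry, Dev. Math. \textbf{28}, Springer, 2013.

\bibitem{CE} J.~Chaika, A.~Eskin, \emph{M\"obius disjointness for interval exchange transformations on three intervals}, J. Mod. Dyn. \textbf{14} (2019).

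\bibitem{EG} M.~Etedadialiabadi, S.~Gao, \emph{Sarnak's conjecture for rank-one subshifts}, arXiv:2109.01200.

\bibitem{Fe1} S.~Ferenczi, \emph{Rank and symbolic complexity}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 663--682.

\bibitem{Fe2} S.~Ferenczi, \emph{Systems of finite rank}, Colloq. Math. \textbf{73} (1997).

\bibitem{FM} S.~Ferenczi, C.~Mauduit, \emph{On Sarnak's conjecture and Veech's question for interval exchanges}, J. Anal. Math. \textbf{134} (2018).

\bibitem{FH} N.~Frantzikinakis, B.~Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. \textbf{187} (2018), 869--931.

\bibitem{HWY} W.~Huang, Z.~Wang, X.~Ye, \emph{Measure complexity and M\"obius disjointness}, Adv. Math. \textbf{347} (2019).

\bibitem{KLR} A.~Kanigowski, M.~Lema\'nczyk, M.~Radziwi\l\l, \emph{Rigidity in dynamics and M\"obius disjointness}, Fund. Math. \textbf{255} (2021).

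\bibitem{Ka} I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta Math. Hungar. \textbf{47} (1986).

\bibitem{KL} J.~Ku\l aga-Przymus, M.~Lema\'nczyk, \emph{Sarnak's conjecture from the ergodic theory point of view}, arXiv:2009.04757.

\bibitem{MRT} K.~Matom\"aki, M.~Radziwi\l\l, T.~Tao, \emph{Fourier uniformity of bounded multiplicative functions in short intervals on average}, Invent. Math. \textbf{220} (2020).

\bibitem{Mc} R.~McNamara, \emph{Sarnak's conjecture for sequences of almost quadratic word growth}, Ergodic Theory Dynam. Systems \textbf{41} (2021).

\bibitem{Mu} C.~M\"ullner, \emph{Automatic sequences fulfill the Sarnak conjecture}, Duke Math. J. \textbf{166} (2017).

\bibitem{OA} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint dated September 24, 2026, \texttt{github.com/openai/math}, result 007.

\bibitem{Qu} M.~Queff\'elec, \emph{Substitution dynamical systems: spectral analysis}, Lecture Notes in Math. \textbf{1294}, 2nd ed., Springer, 2010.

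\bibitem{Ry} V.~V. Ryzhikov, \emph{Bounded ergodic constructions, disjointness, and weak limits of powers}, Trans. Moscow Math. Soc. \textbf{74} (2013).

\bibitem{Sa} P.~Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, lecture notes, Institute for Advanced Study.

\bibitem{Ta} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).

\bibitem{Ti} C.~Tian, \emph{The topological entropy of the unitary M\"obius function}, arXiv:2612.24742.

\bibitem{Tr} J.~A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{Vo} V.~Vojdanovski, \emph{Ordinary Chowla correlations of all orders}, preprint, Hexagon 2612.02033v2 (2026).

\bibitem{Wa} M.~N. Walsh, \emph{Local uniformity through larger scales}, Geom. Funct. Anal. \textbf{31} (2021).

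\end{thebibliography}

\end{document}
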